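\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\zbar}{\bar{z}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\title[Calder\'on's problem and the nonlinear Beltrami equation]
{Calder\'on's inverse problem and\\ the nonlinear Beltrami equation}
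\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Nonlinear Beltrami equation, Calder\'on's problem, partial data, measurable coefficients, quasiconformal mappings}
\subjclass[2020]{Primary 35R30, 30C62; Secondary 35J62, 35J46}

\begin{document}

\frenchspacing

\begin{abstract}
We prove that a nonlinear Beltrami equation $\partial_{\zbar}f=\cH(z,\partial_z f)$, merely measurable in $z$, is determined up to a quasiconformal change of variables by measurements on an arbitrarily short boundary arc. This solves Calder\'on's problem with partial data for all uniformly elliptic equations $\dv A(z,\nabla u)=0$ in simply connected planar Lipschitz domains. In particular, a bounded measurable scalar conductivity is determined by its local Dirichlet-to-Neumann map. The proof is topological, and uses neither linearization nor complex geometrical optics solutions.
\end{abstract}

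\maketitle

\section{Introduction}

\noindent A linear elliptic equation in the plane can be recovered from its solutions in two senses. If the solutions are known in the interior, then a two-dimensional linear family of quasiconformal solutions to
\begin{equation*}
\partial_{\zbar}f=\mu(z)\,\partial_z f+\nu(z)\,\overline{\partial_z f}
\end{equation*}
already determines $\mu$ and $\nu$, see \cite{AN}, \cite{AJ}. If they are known only on the boundary, one arrives at the problem of Calder\'on \cite{Cal}, which Astala and P\"aiv\"arinta \cite{AP} solved for bounded measurable conductivities by way of the same equation. Astala, Clop, Faraco and J\"a\"askel\"ainen \cite{ACFJ} carried the first result over to the nonlinear Beltrami equation
\begin{equation}\label{Heq}
\partial_{\zbar}f(z)=\cH(z,\partial_z f(z))\qquad\text{for almost every } z\in\Omega .
\end{equation}
Under H\"older regularity and a uniqueness hypothesis, they showed that the manifold of homeomorphic solutions determines $\cH$, and they asked how much regularity such a correspondence requires.

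Here we take up the second question, in which the interior values of the solutions are hidden. We show that nothing beyond ellipticity is needed, and that any one boundary arc suffices. By a \emph{structure function} we mean a map $\cH:\Omega\times\C\to\C$ with the following properties.
\begin{enumerate}[(H1)]
\item There is $k=\frac{K-1}{K+1}<1$ such that, for almost every $z$,
$$
\cH(z,0)=0,\qquad |\cH(z,w_1)-\cH(z,w_2)|\leq k\,|w_1-w_2|\quad\text{for all } w_1,w_2\in\C .
$$
\item The function $z\mapsto\cH(z,w)$ is measurable for each $w\in\C$.
\end{enumerate}
Unless otherwise stated, $\Omega\subset\C$ is a bounded simply connected Lipschitz domain, and $\Gamma$ is either a nonempty open arc of $\partial\Omega$ or all of $\partial\Omega$. Boundary values are traces.

\begin{defn}[Boundary data]\label{defdata}
The \emph{boundary data} of $\cH$ on $\Gamma$ is the set
$$
\cB_\Gamma(\cH)=\big\{f|_\Gamma \;:\; f\in W^{1,2}(\Omega,\C)\text{ solves \eqref{Heq}, and }\Im f=0\text{ on }\partial\Omega\setminus\Gamma\big\}.
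$$
\end{defn}

There is one evident obstruction to recovering $\cH$. If $\Phi$ is quasiconformal, the maps $f\circ\Phi^{-1}$, with $f$ solving \eqref{Heq}, are the solutions of another equation of the same kind. We write $\Phi_*\cH$ for its structure function, see Section~\ref{secH}. If $\Phi$ maps $\Omega$ onto itself and fixes the points of $\Gamma$, the boundary data do not change. Our main result says that there is no other obstruction.

\begin{thm}\label{main}
Let $\cH_1$ and $\cH_2$ satisfy (H1) and (H2). Then $\cB_\Gamma(\cH_1)=\cB_\Gamma(\cH_2)$ if and only if $\cH_2=\Phi_*\cH_1$ for a quasiconformal map $\Phi$ of $\Omega$ onto itself that is the identity on $\Gamma$.
\end{thm}

Equation \eqref{Heq} is equivalent to the divergence equation
\begin{equation}\label{Aeq}
\dv A(z,\nabla u)=0 .
\end{equation}
We call $A:\Omega\times\R^2\to\R^2$ a \emph{conductivity} if it is measurable in $z$, if $A(z,0)=0$, and if for some $K<\infty$, almost every $z$ and all $\xi_1,\xi_2$,
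\begin{equation}\label{ell}
|\xi_1-\xi_2|^2+|A(z,\xi_1)-A(z,\xi_2)|^2\leq\Big(K+\frac1K\Big)\big\langle \xi_1-\xi_2,\,A(z,\xi_1)-A(z,\xi_2)\big\rangle .
\end{equation}
This just says that $A(z,\cdot)$ is Lipschitz and strongly monotone, uniformly in $z$. No differentiability, symmetry or variational structure is assumed. Let $X_\Gamma$ be the space of real functions in $W^{1,2}(\Omega)$ that vanish on $\partial\Omega\setminus\Gamma$. For $\varphi\in X_\Gamma$ there is a unique solution $u_\varphi\in\varphi+W^{1,2}_0(\Omega)$ of \eqref{Aeq}, and the \emph{local Dirichlet-to-Neumann map} is given by
$$
\langle\Lambda_{A,\Gamma}(\varphi),\psi\rangle=\int_\Omega\langle A(z,\nabla u_\varphi),\nabla\psi\rangle,\qquad \varphi,\psi\in X_\Gamma .
$$
Thus voltages are applied on $\Gamma$ only, and currents are measured on $\Gamma$ only. A quasiconformal change of variables acts by
\begin{equation}\label{push}
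(\Phi_*A)(\Phi(z),\xi)=\frac{D\Phi(z)\,A\big(z,D\Phi(z)^T\xi\big)}{\det D\Phi(z)} .
\end{equation}

\begin{thm}\label{calderon}
Two conductivities satisfy $\Lambda_{A_1,\Gamma}=\Lambda_{A_2,\Gamma}$ if and only if $A_2=\Phi_*A_1$ for a quasiconformal map $\Phi$ of $\Omega$ onto itself that is the identity on $\Gamma$.
\end{thm}

For isotropic media the ambiguity disappears.

\begin{cor}\label{iso}
Suppose that the conductivities have the form $A_j(z,\xi)=\sigma_j(z,\xi)\,\xi$ with real-valued $\sigma_j$. If $\Lambda_{A_1,\Gamma}=\Lambda_{A_2,\Gamma}$, then $A_1=A_2$. In particular, a function $\sigma>0$ with $\sigma,1/\sigma\in L^\infty(\Omega)$ is determined by the Dirichlet-to-Neumann map of $\dv(\sigma\nabla u)=0$ on any boundary arc.
\end{cor}

For linear equations and $\Gamma=\partial\Omega$, uniqueness in the plane is due to Nachman \cite{Nac} for $\sigma\in W^{2,p}$, to Brown and Uhlmann \cite{BU} for $\sigma\in W^{1,p}$ with $p>2$, and to Astala and P\"aiv\"arinta \cite{AP} for $\sigma\in L^\infty$. The case of symmetric matrices with measurable entries is due to Astala, Lassas and P\"aiv\"arinta \cite{ALP}, following Sylvester \cite{Syl}. Theorem~\ref{calderon} contains these results, and its proof does not use them. With data on an arc, uniqueness was proved for smooth coefficients by Imanuvilov, Uhlmann and Yamamoto \cite{IUY}, \cite{IUY2}; see also Guillarmou and Tzou \cite{GT} for surfaces. For measurable coefficients, \cite{ALP} has a partial data theorem that uses both the local Dirichlet-to-Neumann map and the local Neumann-to-Dirichlet map. As far as we know, Corollary~\ref{iso} is new already for linear equations.

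For nonlinear equations the established method is to linearize the boundary map, once or repeatedly, and to appeal to the linear theory. See for instance \cite{SU}, \cite{HS}, \cite{KN}, \cite{CFKKU}, \cite{LW}, \cite{CF}. These works require regularity in $z$, and either they assume a special dependence on the gradient or they recover a Taylor expansion in it. The method of \cite{AP}, for its part, rests on a $\bar\partial$-equation in the frequency of the exponentially growing solutions, and that equation comes from linearity.

\medskip

We replace both methods by an argument with solutions that have no branch points. Its first ingredient is a nonlinear Runge theorem.

\begin{thm}\label{runge}
Let $\cH$ be a structure function in a bounded domain $\Omega$. Let $U\subset\Omega$ be an open set with finitely many components $U_1,\dots,U_m$, each simply connected, and let $f$ be a locally injective solution of \eqref{Heq} in $U$. Then there are locally injective solutions $F_n$ in $\Omega$ and constants $c_{n,j}$ such that $F_n-c_{n,j}\to f$ locally uniformly in $U_j$, for each $j$.
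\end{thm}

Now suppose that two equations have the same boundary data, and let $F^*$ denote the solution of the second equation with the same boundary values as a solution $F$ of the first. We construct the approximating solutions $F$ so that
$$
F=F^*\circ\Phi_F
$$
with $\Phi_F$ quasiconformal. However fast $F$ grows, the distortion of $\Phi_F$ is at most $K^2$. To see that $\Phi_F$ does not depend on $F$, we take two such solutions $F$ and $G$, cut the domain along a line, and approximate $F$ on one side and $G$ on the other. The changes of variables attached to the approximants subconverge to a homeomorphism. By unique continuation, it equals $\Phi_F$ on one side and $\Phi_G$ on the other. Hence $\Phi_F=\Phi_G$ on the line, and the line is arbitrary.

Several ideas are borrowed. As in \cite{ACFJS} and \cite{ACFJ}, the quasiregularity of the difference of two solutions is the substitute for linearity. Writing solutions as $h\circ\chi$, with $h$ holomorphic and $\chi$ found by a fixed point theorem, is classical \cite{AIM}. The passage to the Beltrami equation is that of \cite{AP}, and reflection in the inaccessible boundary is used in \cite{ALP}. Runge approximation entered inverse problems with Kohn and Vogelius \cite{KV}. Avoiding critical points by approximating the logarithm of the derivative is the idea of Gunning and Narasimhan \cite{GN}, and our continuation argument is Browder's \cite{Bro}.

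\smallskip

Section~\ref{secH} collects the basic properties of \eqref{Heq}. In Section~\ref{secLI} we construct the locally injective solutions and prove Theorem~\ref{runge}. Section~\ref{secmain} contains the proofs of Theorems~\ref{main} and~\ref{calderon} and of Corollary~\ref{iso}, and ends with some extensions and limitations of the method.

\section{$\cH$-equations}\label{secH}

\noindent Solutions are always taken in $W^{1,2}_{\loc}$, and constants count as quasiregular maps. We use freely the basic theory of planar quasiregular maps from \cite[Chapters 3 and 5]{AIM}. In particular, by the Sto\"ilow factorization a $K$-quasiregular map of a bounded simply connected domain is the composition of a $K$-quasiconformal map onto the unit disk $\D$ and a holomorphic function.

\begin{lem}\label{basic}
Let $f$ and $g$ solve \eqref{Heq} in a domain $V$.
\begin{enumerate}[(a)]
\item The maps $f$ and $f-g$ are $K$-quasiregular, and $f+c$ is a solution for every $c\in\C$. In particular $f-g$ obeys the maximum principle, and $f\equiv g$ if $f=g$ on a nonempty open set.
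\item A locally uniform limit of solutions is a solution.
\item If $V=\Omega$ and $f,g\in W^{1,2}(\Omega)$ have the same trace on an open arc, then $f\equiv g$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from (H1). If solutions $f_n$ converge locally uniformly, the Caccioppoli inequality for the quasiregular maps $f_n-f_m$ shows that they converge in $W^{1,2}_{\loc}$. This gives (b). For (c), extend $f-g$ by zero to a small disk centred on the arc. The extension is quasiregular and vanishes on an open set.
\end{proof}

We next recall the relation between \eqref{Heq} and \eqref{Aeq}, see \cite[Section 2]{ACFJK}. Identify $\R^2$ with $\C$. In the simply connected domain $\Omega$, a function $u\in W^{1,2}(\Omega)$ solves \eqref{Aeq} if and only if $\nabla v=-iA(z,\nabla u)$ for some real $v\in W^{1,2}(\Omega)$. For $f=v+iu$ we have
$$
\partial_{\zbar}f=\tfrac12(\nabla v+i\nabla u),\qquad \overline{\partial_z f}=\tfrac12(\nabla v-i\nabla u).
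$$
So the relation between $u$ and $v$ is precisely \eqref{Heq}, where
\begin{equation}\label{dict}
\cH\Big(z,\tfrac i2\,\overline{\big(\xi+A(z,\xi)\big)}\Big)=\tfrac i2\big(\xi-A(z,\xi)\big),\qquad\xi\in\C .
\end{equation}
This formula is a bijection between conductivities and structure functions. Indeed, $|\xi-a|\leq k|\xi+a|$ is equivalent to $|\xi|^2+|a|^2\leq(K+\frac1K)\langle\xi,a\rangle$. Given $A$, the map $\xi\mapsto\xi+A(z,\xi)$ is a bijection by strong monotonicity. Given $\cH$, one solves \eqref{dict} for $A$ by the contraction principle.

If $\Phi$ is quasiconformal, \eqref{push} defines a conductivity on $\Phi(\Omega)$, possibly with a larger $K$. We let $\Phi_*\cH$ be the corresponding structure function. By the chain rule, $f$ solves the $\cH$-equation in an open set $V$ if and only if $f\circ\Phi^{-1}$ solves the $\Phi_*\cH$-equation in $\Phi(V)$. Also $(\Psi\circ\Phi)_*=\Psi_*\Phi_*$.

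A quasiconformal self-map $\Phi$ of $\Omega$ extends to a homeomorphism of $\overline\Omega$, and $\varphi\mapsto\varphi\circ\Phi^{-1}$ is an isomorphism of $W^{1,2}(\Omega)$ that preserves $W^{1,2}_0(\Omega)$. If $\Phi$ is the identity on $\Gamma$, this operator also preserves $X_\Gamma$ and leaves traces on $\Gamma$ unchanged. This is clear for functions continuous in $\overline\Omega$, and these are dense in $W^{1,2}(\Omega)$ and in $X_\Gamma$. The ``if'' parts of Theorems~\ref{main} and~\ref{calderon} follow at once by changing variables.

\smallskip

Let $\cC$ and $\cS$ be the Cauchy and Beurling transforms. Thus $\partial_{\zbar}\cC\varrho=\varrho$ and $\partial_z\cC\varrho=\cS\varrho$ for compactly supported $\varrho\in L^2(\C)$, and $\cS$ is an isometry of $L^2(\C)$.

\begin{lem}\label{local}
Let $\cH$ and $\widetilde\cH$ be structure functions in $\Omega$. If, in every disk contained in $\Omega$, each solution of the $\cH$-equation also solves the $\widetilde\cH$-equation, then $\cH(z,\cdot)=\widetilde\cH(z,\cdot)$ for almost every $z$.
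\end{lem}

\begin{proof}
Fix $w\in\C$ and a Lebesgue point $z_0$ of the bounded functions $\cH(\cdot,w)$ and $\widetilde\cH(\cdot,w)$. Put $w'=\cH(z_0,w)$ and $B=\D(z_0,r)$. By the contraction principle there is $\varrho\in L^2(B)$ with $\varrho=\cH(z,w+\cS\varrho)-w'$ in $B$, and
$$
(1-k)\|\varrho\|_2\leq\|\cH(\cdot,w)-w'\|_{L^2(B)}=o(r)\qquad\text{as } r\to0 .
$$
The map $wz+w'\zbar+\cC\varrho$ solves the $\cH$-equation in $B$. Hence also $w'+\varrho=\widetilde\cH(z,w+\cS\varrho)$ in $B$, so that $\|\widetilde\cH(\cdot,w)-w'\|_{L^2(B)}\leq2\|\varrho\|_2=o(r)$. Therefore $\widetilde\cH(z_0,w)=w'$. It remains to let $w$ run through a countable dense set.
\end{proof}

Finally we fix notation for the reflection in the real axis. A map $F$ of $\C$ is \emph{symmetric} if $F(\zbar)=\overline{F(z)}$. A structure function on $\C$ is \emph{symmetric} if $\cH(\zbar,\bar w)=\overline{\cH(z,w)}$. Let
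$$
\cQ=\big\{\chi:\C\to\C \text{ symmetric, $K$-quasiregular, holomorphic in }\C\setminus\overline\D,\ \chi(z)=z+O(1/z)\big\}.
$$
Each $\chi\in\cQ$ is the principal solution of a linear Beltrami equation, and so it is a $K$-quasiconformal homeomorphism. It is increasing on $\R$ and preserves the upper half-plane. The set $\cQ$ is compact for uniform convergence on $\C$, and $\chi_n\to\chi$ in $\cQ$ implies $\chi_n^{-1}\to\chi^{-1}$ uniformly.

If $\cH$ is symmetric, satisfies (H1) and (H2), and vanishes for $z\notin\D$, then
\begin{equation}\label{principal}
\varrho=\cH(z,1+\cS\varrho)
\end{equation}
has a unique solution in $L^2(\D)$. The map $z+\cC\varrho$ solves \eqref{Heq} in $\C$ and is symmetric by uniqueness, so it belongs to $\cQ$. We call it the \emph{principal solution}.

\section{Locally injective solutions}\label{secLI}

\noindent Throughout this section $\cH_1$ and $\cH_2$ are symmetric structure functions on $\C$, with the same constant $k$, that vanish for $z\notin\D$. We assume the following.
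\begin{enumerate}[(B)]
\item Every symmetric solution $F$ of the $\cH_1$-equation in $\C$ coincides outside $\D$ with a solution $F^*$ of the $\cH_2$-equation in $\C$.
\end{enumerate}
By the maximum principle $F^*$ is unique, hence symmetric, and for two such solutions $F$ and $G$,
\begin{equation}\label{maxpr}
\sup_{\D}|F^*-G^*|\leq\sup_{\partial\D}|F-G| .
\end{equation}

\begin{defn}[Matched solution]\label{defmatched}
A symmetric solution $F$ of the $\cH_1$-equation in $\C$ is \emph{matched} if
$$
F=h\circ\chi\qquad\text{and}\qquad F^*=h\circ\chi^*,
$$
where $h$ is entire, $h'$ has no zeros, and $\chi,\chi^*\in\cQ$ coincide outside $\D$. We then put $\Phi_F=(\chi^*)^{-1}\circ\chi$.
\end{defn}

The map $\Phi_F$ is symmetric and $K^2$-quasiconformal, it is the identity outside $\D$, and $F^*\circ\Phi_F=F$. Since $F^*$ is a local homeomorphism, the last two properties determine $\Phi_F$ among continuous maps.

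It is not clear that every locally injective solution is matched, because a closed curve can bound two inequivalent immersed disks (Milnor's example, see \cite{Poe}). The purpose of this section is to show that there are nevertheless enough matched solutions.

\begin{thm}\label{approx}
Let $U$ be a bounded open subset of the upper half-plane with finitely many components $U_1,\dots,U_m$, each simply connected. Let $f$ be a locally injective solution of the $\cH_1$-equation in $U$. Then there are matched solutions $F_n$ and constants $c_{n,j}$ such that $F_n-c_{n,j}\to f$ locally uniformly in $U_j$, for each $j$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{runge}]
After a translation and a dilation, $\Omega$ lies in the upper half of $\D$. Extend $\cH$ by reflection, and then by zero. Condition (B) is trivial for $\cH_1=\cH_2=\cH$, and Theorem~\ref{approx} applies.
\end{proof}

In looking for $F_n=h\circ\chi$ we do not know $\chi$ in advance. We therefore attach to \emph{every} $\chi\in\cQ$ a holomorphic function $G_\chi$ without critical points, in such a way that $G_\chi\circ\chi$ can solve the equation only if it equals $f$ up to constants. This is done in Subsection~\ref{subtangent}. In Subsection~\ref{subcont} we solve the equation with $h$ depending on $\chi$, and in Subsection~\ref{subproof} we take for $h$ an approximation of $G_\chi$.

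\subsection{Prescribing the tangent direction}\label{subtangent}

Let $g$ be holomorphic near $\overline\D$ with $g'\neq0$ in $\overline\D$, and fix a continuous branch of $\arg g'$ there. The unit tangent of the curve $g|_{\partial\D}$ is
$$
\tau(\zeta)=\frac{i\zeta g'(\zeta)}{|g'(\zeta)|},\qquad\zeta\in\partial\D .
$$
Let $\beta$ be a quasiconformal self-map of $\D$ with $\beta(1)=1$. By Mori's theorem $\beta$ and $\beta^{-1}$ are H\"older continuous in $\overline\D$. Since $\beta$ preserves the orientation of the circle, $\zeta/\beta(\zeta)$ has a continuous argument on $\partial\D$ that vanishes at $1$. Harmonic conjugation is bounded on the H\"older classes (Privalov's theorem, \cite[Theorem 5.8]{Dur}). Hence there is a unique function $\Theta_\beta$, holomorphic in $\D$ and continuous in $\overline\D$, such that
\begin{equation}\label{theta}
\begin{aligned}
\Im\Theta_\beta(\beta(\zeta))&=\arg g'(\zeta)+\arg\frac{\zeta}{\beta(\zeta)},\qquad\zeta\in\partial\D,\\
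\int_{\partial\D}|\exp\Theta_\beta(\eta)|\,|d\eta|&=\int_{\partial\D}|g'(\zeta)|\,|d\zeta| .
\end{aligned}
\end{equation}
Let $g_\beta$ be the primitive of $\exp\Theta_\beta$ that vanishes at $0$. It is $C^1$ in $\overline\D$, and
\begin{equation}\label{tangent}
i\eta\,g_\beta'(\eta)=|g_\beta'(\eta)|\,\tau(\beta^{-1}(\eta)),\qquad\eta\in\partial\D .
\end{equation}
Thus the curves $g_\beta\circ\beta$ and $g$ have the same length, and the same direction at each value of the parameter.

\begin{lem}\label{rigid}
If $W=g_\beta\circ\beta-g$ is quasiregular in $\D$, then it is constant.
\end{lem}

\begin{proof}
The map $W$ is continuous in $\overline\D$. By \eqref{tangent} it has bounded variation on the circle, with $dW=\tau\,dm$ for the real measure
$$
m=(\beta^{-1})_*\big(|g_\beta'|\,|d\eta|\big)-|g'|\,|d\zeta| .
$$
By \eqref{theta}, $m$ has total mass zero.

Write $W=p\circ\gamma$, where $p$ is holomorphic and $\gamma$ is a quasiconformal self-map of $\D$ with $\gamma(1)=1$. Then $p$ is continuous in $\overline\D$ and of bounded variation on the circle, where $dp=(\tau\circ\gamma^{-1})\,d(\gamma_*m)$. By the theorem of F. and M. Riesz \cite[Theorems 3.10 and 3.11]{Dur}, $p'$ lies in the Hardy space $H^1$ and $dp=i\eta p'(\eta)|d\eta|$. Hence $\gamma_*m=q\,|d\eta|$ for a real $q\in L^1(\partial\D)$ of mean zero, and $i\eta p'=q\cdot(\tau\circ\gamma^{-1})$ almost everywhere. Comparing with \eqref{tangent} for $\gamma$, we find
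$$
\frac{p'}{g_\gamma'}=\frac{q}{|g_\gamma'|}\qquad\text{almost everywhere on }\partial\D .
$$
Since $1/g_\gamma'$ is bounded, the left side is an $H^1$ function. Its boundary values are real, so it is a real constant $c$. Then $q=c|g_\gamma'|$ has mean zero, which forces $c=0$ and $p'\equiv0$.
\end{proof}

\begin{lem}\label{model}
Let $\omega$ be a quasiconformal map defined near $\overline\D$, and let $L=\omega(\D)$. To each $\chi\in\cQ$ one can attach a quasiconformal self-map $\beta_\chi$ of $\D$ fixing $1$, and holomorphic functions $G_\chi$ and $\ell_\chi$ on $\chi(L)$, such that
\begin{enumerate}[(a)]
\item $G_\chi\circ\chi\circ\omega=g_{\beta_\chi}\circ\beta_\chi$ in $\D$, and $G_\chi'=\exp\ell_\chi$;
\item the function $(\chi,z)\mapsto\ell_\chi(\chi(z))$ is continuous on $\cQ\times L$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho_\chi$ be the Riemann map of $\D$ onto the Jordan domain $\chi(L)$ with $\rho_\chi(0)=\chi(\omega(0))$ and $\rho_\chi(1)=\chi(\omega(1))$. Put
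$$
\beta_\chi=\rho_\chi^{-1}\circ\chi\circ\omega,\qquad G_\chi=g_{\beta_\chi}\circ\rho_\chi^{-1},\qquad \ell_\chi=\big(\Theta_{\beta_\chi}-\log\rho_\chi'\big)\circ\rho_\chi^{-1}.
$$
Then (a) holds for any branch of $\log\rho_\chi'$.

The maps $\beta_\chi$ fix $0$ and $1$ and have uniformly bounded distortion. So they and their inverses are uniformly H\"older continuous in $\overline\D$. Suppose that $\chi_n\to\chi$, and that $\beta_{\chi_n}\to\beta$ along a subsequence. Then $\rho_{\chi_n}=\chi_n\circ\omega\circ\beta_{\chi_n}^{-1}$ converges uniformly to $\chi\circ\omega\circ\beta^{-1}$. The limit is a Riemann map of $\chi(L)$ with the required normalization, and so $\beta=\beta_\chi$. Thus $\beta_\chi$, $\beta_\chi^{-1}$ and $\rho_\chi$ depend continuously on $\chi$, uniformly in $\overline\D$. The boundary values of $\Im\Theta_{\beta_\chi}$ are then continuous in $\chi$ for the uniform norm and bounded in a H\"older norm. Hence they are continuous in $\chi$ for a weaker H\"older norm. By Privalov's theorem and \eqref{theta}, $\Theta_{\beta_\chi}$ depends continuously on $\chi$, uniformly in $\overline\D$.

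It remains to choose the branch. Join $(1,-1)$ to $(\omega(1),\omega(0))$ by a fixed path $(a_s,b_s)$ of pairs of distinct points. Starting from the real logarithm of $\chi(1)-\chi(-1)>0$, continue $\log(\chi(a_s)-\chi(b_s))$ along the path. This gives a logarithm of $\rho_\chi(1)-\rho_\chi(0)$ that is continuous in $\chi$. The function $(\rho_\chi(\eta)-\rho_\chi(0))/\eta$ is continuous and zero-free on $\cQ\times\overline\D$. Continuing its logarithm from $\eta=1$ to $\eta=0$ gives a continuous choice of $\log\rho_\chi'(0)$, and hence a branch of $\log\rho_\chi'(\eta)$ that is continuous on $\cQ\times\D$. Now (b) follows, because $\rho_\chi^{-1}(\chi(z))=\beta_\chi(\omega^{-1}(z))$.
\end{proof}

\subsection{Construction of matched solutions}\label{subcont}

\begin{prop}\label{fixed}
Let $\chi\mapsto P_\chi$ be a continuous map from $\cQ$ to the polynomials with real coefficients and degree at most $N$. Then there is $\chi\in\cQ$ such that
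$$
F=h\circ\chi,\qquad h(\zeta)=\int_0^\zeta\exp P_\chi ,
$$
is a matched solution.
\end{prop}

\begin{proof}
Let $\cX$ be the closed convex hull of $\cQ$ for the uniform distance. It is a compact convex set of continuous symmetric maps. By Tietze's theorem we may assume that $P_\chi$ is defined and continuous on $\cX$. For $(t,\chi)\in[0,1]\times\cX$ put
$$
h_{t,\chi}(\zeta)=\int_0^\zeta\exp(tP_\chi),\qquad a=h_{t,\chi}'\circ\chi,\qquad \cH^a(z,w)=\frac{\cH_1(z,a(z)w)}{a(z)} .
$$
The function $a$ is continuous, symmetric and zero-free. Therefore $\cH^a$ is a symmetric structure function, with the same constant $k$, that vanishes outside $\D$. Let $T(t,\chi)\in\cQ$ be its principal solution.

The map $T$ is continuous. Indeed, if $(t_n,\chi_n)\to(t,\chi)$, then $a_n\to a$ uniformly in $\overline\D$, and the solutions of \eqref{principal} satisfy
$$
(1-k)\|\varrho_n-\varrho\|_2\leq\|\cH^{a_n}(\cdot,1+\cS\varrho)-\cH^{a}(\cdot,1+\cS\varrho)\|_2\to0
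$$
by dominated convergence. So $T(t_n,\chi_n)\to T(t,\chi)$ in $L^2_{\loc}$, and then uniformly, as $\cQ$ is compact.

Consider the compact set
$$
Z=\{(t,\chi)\in[0,1]\times\cX\;:\;T(t,\chi)=\chi\}.
$$
If $(t,\chi)\in Z$, then $\chi\in\cQ$, and $F=h_{t,\chi}\circ\chi$ is a symmetric solution of the $\cH_1$-equation, since
$$
\partial_{\zbar}F=a\,\partial_{\zbar}\chi=\cH_1(z,a\,\partial_z\chi)=\cH_1(z,\partial_zF).
$$
By \eqref{maxpr}, both $F$ and $F^*$ depend continuously on $(t,\chi)\in Z$, locally uniformly in $\C$. Let $Z_0$ be the set of $(t,\chi)\in Z$ for which $F^*=h_{t,\chi}\circ\chi^*$ with some $\chi^*\in\cQ$ equal to $\chi$ outside $\D$. We must show that $Z_0$ has a point with $t=1$.

Every point of $Z$ with $t=0$ lies in $Z_0$, because then $h_{t,\chi}$ is the identity and $F^*\in\cQ$. The set $Z_0$ is closed, by the compactness of $\cQ$.

We claim that $Z_0$ is also open in $Z$. Let $(t_n,\chi_n)\in Z$ converge to $(t,\chi)\in Z_0$. Write $h_n$, $F_n$ and $h$, $F$ for the corresponding functions, so that $F^*=h\circ\chi^*$. Let $B$ be the closed disk of radius $2$ about the origin. Since $h'$ has no zeros and $h_n\to h$ locally uniformly, there are $r,\delta>0$ such that, for large $n$ and all $\zeta\in\chi^*(B)$,
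$$
h_n\text{ is injective in }\D(\zeta,2r),\qquad h_n(\D(\zeta,r))\supset\D(h(\zeta),\delta).
$$
For large $n$ we also have $|F_n^*-F^*|<\delta$ and $|\chi_n-\chi|<r$ in $B$. So for $z\in B$ there is a unique point $\chi_n^*(z)\in\D(\chi^*(z),r)$ with
$$
h_n(\chi_n^*(z))=F_n^*(z).
$$
Near each point, $\chi_n^*$ is the composition of $F_n^*$ with one local inverse of $h_n$. Hence it is $K$-quasiregular. By uniqueness it is symmetric, and it equals $\chi_n$ in $B\setminus\D$, where $\chi^*=\chi$ and $F_n^*=h_n\circ\chi_n$. Extending it by $\chi_n$ outside $B$, we get an element of $\cQ$. Thus $(t_n,\chi_n)\in Z_0$, as claimed.

Suppose now that $Z_0$ has no point with $t=1$. Then
$$
Z_0\cup(\{0\}\times\cX)\qquad\text{and}\qquad(Z\setminus Z_0)\cup(\{1\}\times\cX)
$$
are disjoint closed sets. Choose a continuous function $\theta:[0,1]\times\cX\to[0,1]$ equal to $1$ on the first set and to $0$ on the second. By Schauder's theorem the map $(\theta,T)$ has a fixed point $(t,\chi)$, and this point lies in $Z$. If it is in $Z_0$, then $t=1$. If it is not in $Z_0$, then $t=0$. Both cases are impossible.
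\end{proof}

\subsection{Proof of Theorem~\ref{approx}}\label{subproof}

In each component write $f=g_j\circ\omega_j^{-1}$, where $\omega_j:\D\to U_j$ is quasiconformal and $g_j$ is holomorphic. As $f$ is locally injective, $g_j'$ has no zeros. By a diagonal argument it is enough to prove the theorem with $U_j$ replaced by $L_j=\omega_j(r\D)$, for each $r<1$. After a dilation of the disk we may thus assume that $\omega_j$ and $g_j$ are defined near $\overline\D$, that $g_j'\neq0$ in $\overline\D$, and that $L_j=\omega_j(\D)$.

Let $L=L_1\cup\dots\cup L_m$. Lemma~\ref{model}, applied to each pair $(g_j,\omega_j)$, defines $G_\chi$ and $\ell_\chi$ on $\chi(L)$ for all $\chi\in\cQ$. Let $E_n$ be the union of the sets $\omega_j\big((1-\frac1n)\overline\D\big)$, $n\geq2$.

Fix $n$. For $\chi\in\cQ$, the set $\chi(E_n)$ and its mirror image in the real axis form a finite union of disjoint closed Jordan domains. This union has connected complement. Extend $\ell_\chi$ to the mirror image of $\chi(L)$ by symmetry. By Runge's theorem there is a polynomial $P$ that is within $1/n$ of $\ell_\chi$ on the union. Replacing $P(\zeta)$ by $\frac12\big(P(\zeta)+\overline{P(\bar\zeta)}\big)$, we may take its coefficients real. In particular
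\begin{equation}\label{close}
\max_{z\in E_n}\big|P(\chi(z))-\ell_\chi(\chi(z))\big|<\frac1n .
\end{equation}
By Lemma~\ref{model}\,(b) this inequality is an open condition on $\chi$, and it is a convex condition on $P$. A finite partition of unity on $\cQ$ therefore gives a continuous family $P_\chi$ of real polynomials of bounded degree, such that \eqref{close} holds with $P=P_\chi$ for every $\chi\in\cQ$.

Proposition~\ref{fixed} now gives a matched solution $F_n=h_n\circ\chi_n$, where $h_n'=\exp P_n$ and \eqref{close} holds for the pair $(P_n,\chi_n)$. Pass to a subsequence along which $\chi_n\to\chi\in\cQ$. By \eqref{close} and Lemma~\ref{model}\,(b), $P_n\to\ell_\chi$ locally uniformly in $\chi(L)$. Hence $h_n'\to G_\chi'$ there, and for suitable constants
$$
F_n-c_{n,j}\to G_\chi\circ\chi\qquad\text{locally uniformly in }L_j .
$$
By Lemma~\ref{basic}\,(b) the limit solves the $\cH_1$-equation in $L_j$. So does $f$, and therefore $(G_\chi\circ\chi-f)\circ\omega_j$ is quasiregular in $\D$. By Lemma~\ref{model}\,(a) this map has the form $g_\beta\circ\beta-g$ with $g=g_j$. It is constant by Lemma~\ref{rigid}. Absorbing the constant into $c_{n,j}$ completes the proof. \qed

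\section{From $\cB$ to $\cH$}\label{secmain}

\noindent We first keep the setting of Section~\ref{secLI}, and write $\D^+$ for the upper half of $\D$. Matched solutions exist by Proposition~\ref{fixed}, and each of them provides a change of variables. The main point is that these all agree.

\begin{prop}\label{same}
If $F$ and $G$ are matched solutions, then $\Phi_F=\Phi_G$.
\end{prop}

\begin{proof}
Both maps are symmetric and continuous, and they are the identity outside $\D$. So it suffices to compare them at a point $z_0\in\D^+$. The vertical line through $z_0$ cuts the rectangle $(-2,2)\times(0,2)$ into two open rectangles $U_1$ and $U_2$. Each of them meets $\C\setminus\overline\D$. Apply Theorem~\ref{approx} to the solution that equals $F$ in $U_1$ and $G$ in $U_2$. We obtain matched solutions $F_n$ such that, locally uniformly,
$$
F_n-c_{n,1}\to F\quad\text{in }U_1,\qquad F_n-c_{n,2}\to G\quad\text{in }U_2 .
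$$
Since $\cQ$ is compact, we may assume that $\Phi_{F_n}\to\Phi$ and $\Phi_{F_n}^{-1}\to\Phi^{-1}$ uniformly, where $\Phi$ is a homeomorphism of $\C$ equal to the identity outside $\D$. Then
$$
F_n^*-c_{n,1}=(F_n-c_{n,1})\circ\Phi_{F_n}^{-1}\to F\circ\Phi^{-1}\qquad\text{locally uniformly in }\Phi(U_1).
$$
By Lemma~\ref{basic}\,(b), $F\circ\Phi^{-1}$ solves the $\cH_2$-equation in the domain $\Phi(U_1)$. On the nonempty open subset $U_1\setminus\overline\D$ of this domain it equals $F$, and hence $F^*$. By Lemma~\ref{basic}\,(a) it equals $F^*$ in all of $\Phi(U_1)$. That is,
$$
F^*\circ\Phi=F=F^*\circ\Phi_F\qquad\text{in }U_1 .
$$
As $F^*$ is a local homeomorphism, the set where $\Phi=\Phi_F$ is open and closed in $U_1$. It contains $U_1\setminus\overline\D$, and so $\Phi=\Phi_F$ in $U_1$. In the same way $\Phi=\Phi_G$ in $U_2$. The point $z_0$ lies in the closure of both rectangles, and by continuity
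$$
\Phi_F(z_0)=\Phi(z_0)=\Phi_G(z_0). \qedhere
$$
\end{proof}

\begin{thm}\label{core}
Let $\cH_1$ and $\cH_2$ be as in Section~\ref{secLI}, satisfying (B). Then there is a $K^2$-quasiconformal map $\Phi$ of $\C$, equal to the identity outside $\D$, such that $\Phi(\D^+)=\D^+$ and $\cH_2=\Phi_*\cH_1$ in $\D^+$.
\end{thm}

\begin{proof}
Let $\Phi$ be the common value of the maps $\Phi_F$. It preserves $\D$ and the upper half-plane, hence also $\D^+$. Let $f$ be a nonconstant solution of the $\cH_1$-equation in a disk $V\subset\D^+$. Outside a discrete set, each point of $V$ lies in a disk $U$ where $f$ is injective. By Theorem~\ref{approx}, $f$ is a locally uniform limit in $U$ of maps $F_n-c_n$ with $F_n$ matched. The maps
$$
(F_n-c_n)\circ\Phi^{-1}=F_n^*-c_n
$$
solve the $\cH_2$-equation, and so $f\circ\Phi^{-1}$ solves it in $\Phi(U)$. It follows that $f$ satisfies the equation with structure function $(\Phi^{-1})_*\cH_2$ almost everywhere in $V$. Lemma~\ref{local} gives $\cH_1=(\Phi^{-1})_*\cH_2$ in $\D^+$.
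\end{proof}

\subsection{Proofs of the main results}

The ``if'' parts were noted in Section~\ref{secH}.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\cB_\Gamma(\cH_1)=\cB_\Gamma(\cH_2)$. Choose an open arc $\Gamma_0\subset\Gamma$ that is not dense in $\partial\Omega$. Directly from Definition~\ref{defdata}, $\cB_{\Gamma_0}(\cH_1)=\cB_{\Gamma_0}(\cH_2)$.

Every bi-Lipschitz embedding of the circle in $\C$ extends to a bi-Lipschitz homeomorphism of $\C$, see \cite{Tuk}. Hence there is an orientation-preserving bi-Lipschitz map of $\overline\Omega$ onto $\overline{\D^+}$ that takes $\Gamma_0$ onto the open upper semicircle. Pushing both equations forward by this map, we may assume that $\Omega=\D^+$ and that $\Gamma_0$ is the semicircle. Extend $\cH_1$ and $\cH_2$ to $\D$ by symmetry, and by zero outside $\D$. Let $k$ be the larger of their two constants.

We verify (B). A symmetric solution $F$ of the $\cH_1$-equation in $\C$ is real on $\R$, so $F|_{\Gamma_0}\in\cB_{\Gamma_0}(\cH_1)$. Thus the $\cH_2$-equation has a solution $f\in W^{1,2}(\D^+)$ that is real on $(-1,1)$ and equals $F$ on $\Gamma_0$. Define $F^*$ to be $f(z)$ in $\D^+$, $\overline{f(\zbar)}$ in the lower half of $\D$, and $F(z)$ outside $\D$. The traces agree on all the interfaces. Therefore $F^*\in W^{1,2}_{\loc}(\C)$, and it solves the $\cH_2$-equation.

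Theorem~\ref{core} gives a quasiconformal self-map $\Phi$ of $\Omega$, equal to the identity on $\Gamma_0$, with $\cH_2=\Phi_*\cH_1$. It remains to see that $\Phi$ fixes all of $\Gamma$. Let $\varphi\in X_\Gamma$ be Lipschitz. Solving the Dirichlet problem for \eqref{Aeq}, we find a solution $f_1\in W^{1,2}(\Omega)$ of the $\cH_1$-equation with $\Im f_1=\varphi$ on $\partial\Omega$. By assumption the $\cH_2$-equation has a solution $f_2\in W^{1,2}(\Omega)$ with $f_2=f_1$ on $\Gamma$ and $\Im f_2=\varphi$ on $\partial\Omega$. Now $f_2$ and $f_1\circ\Phi^{-1}$ solve the same equation and have the same trace on $\Gamma_0$. By Lemma~\ref{basic}\,(c) they coincide. Taking imaginary parts gives $\varphi=\varphi\circ\Phi^{-1}$ on $\partial\Omega$. The functions $\varphi$ separate each point of $\Gamma$ from every other boundary point, and so $\Phi$ is the identity on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{calderon}]
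Suppose that $\Lambda_{A_1,\Gamma}=\Lambda_{A_2,\Gamma}$, and let $\cH_j$ correspond to $A_j$ by \eqref{dict}. Take a solution $f_1=v_1+iu_1\in W^{1,2}(\Omega)$ of the $\cH_1$-equation with $u_1\in X_\Gamma$. Let $u_2$ solve \eqref{Aeq} for $A_2$ with the same boundary values as $u_1$, and let $\nabla v_2=-iA_2(z,\nabla u_2)$. For Lipschitz $\psi\in X_\Gamma$, Stokes' theorem gives
$$
\langle\Lambda_{A_j,\Gamma}(u_1),\psi\rangle=\int_\Omega dv_j\wedge d\psi=\int_{\partial\Omega}v_j\,d\psi .
$$
Since $\Gamma$ is connected, $v_2-v_1$ is constant on $\Gamma$, and we may take the constant to be zero. Then $v_2+iu_2$ solves the $\cH_2$-equation and equals $f_1$ on $\Gamma$. Exchanging the roles of the two equations, we obtain $\cB_\Gamma(\cH_1)=\cB_\Gamma(\cH_2)$. Theorem~\ref{main} now applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{iso}]
By Theorem~\ref{calderon}, $A_2=\Phi_*A_1$. By \eqref{ell}, $\sigma_j(z,\xi)>0$ for $\xi\neq0$. Hence \eqref{push} shows that, at almost every point, $D\Phi\,D\Phi^T\xi$ is parallel to $\xi$ for all $\xi$. Thus $D\Phi$ is a conformal matrix almost everywhere, and $\Phi$ is holomorphic. Since $\Phi(z)-z$ vanishes on $\Gamma$, Lemma~\ref{basic}\,(c) with $\cH=0$ shows that $\Phi$ is the identity.
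\end{proof}

\subsection{Further remarks}

\begin{rem}[Insulated boundary]
In Theorem~\ref{calderon} the inaccessible part of the boundary is grounded. It may be insulated instead. Indeed, if $f=v+iu$ solves \eqref{Heq}, then $-if=u-iv$ solves the equation with structure function $-i\cH(z,iw)$. The flux of $u$ vanishes on an arc exactly when $v$ is constant there. So Theorem~\ref{main}, applied to this structure function, shows that the local Neumann-to-Dirichlet data alone also determine $A$ up to a change of variables fixing $\Gamma$.
\end{rem}

\begin{rem}[Multiply connected domains]
For $\Gamma=\partial\Omega$, Theorem~\ref{calderon} holds in every bounded Lipschitz domain. Take a disk $B\supset\overline\Omega$, and extend both conductivities by $A_j(z,\xi)=\xi$. By gluing, solutions $u_1$ and $u_2$ in $B$ with the same boundary values coincide in $B\setminus\Omega$. Hence the Dirichlet-to-Neumann maps of $B$ agree. Theorem~\ref{calderon} gives a self-map $\Phi$ of $B$ with $A_2=\Phi_*A_1$, and then $u_2\circ\Phi=u_1$. So $u_2(\Phi(z))=u_2(z)$ for all $z\in B\setminus\Omega$ and all solutions $u_2\in W^{1,2}(B)$.

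These solutions separate points. To see this, extend $\cH_2$ by zero and consider its solutions $\phi_a(z)=az+O(1/z)$, $a\in\C$, obtained as in \eqref{principal}. They depend continuously on $a$, and $\phi_a-\phi_b$ is quasiconformal for $a\neq b$. For $z\neq z'$ the map $a\mapsto\phi_a(z)-\phi_a(z')$ is therefore a continuous injection of $\C$, and it cannot be real-valued. Thus some $\Im\phi_a$ separates $z$ from $z'$. It follows that $\Phi$ is the identity in $B\setminus\Omega$.
\end{rem}

\begin{rem}
Uniform ellipticity enters through Lemma~\ref{basic} and the compactness of $\cQ$. The proof therefore does not cover degenerate equations, such as the $p$-Laplace equation with a measurable weight. It also gives no modulus of stability, and it leaves open the case of partial data in multiply connected domains.
\end{rem}

\end{document}
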